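\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\CP}{{\mathbf{CP}}^2}
\newcommand{\CPb}{\overline{\mathbf{CP}}{}^2}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Yh}{\widehat Y}
\newcommand{\ep}{\varepsilon}
\newcommand{\Pf}{\noindent{\em Proof} : }
\newcommand{\EndPf}{\hfill$\Box$\medskip}

\begin{document}

\title[Symplectic $4$-manifolds with $b_2^+=1$ and $c_1^2=8$]
{SIMPLY CONNECTED SYMPLECTIC $4$-MANIFOLDS\\ WITH $b_2^+=1$ AND $c_1^2=8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We glue two copies of a bielliptic surface along a nodal curve and obtain simply connected minimal symplectic $4$-manifolds with $b_2^+=1$ and $c_1^2=8$, of both parities, which are not diffeomorphic to rational surfaces. Thus $S^2\times S^2$ and $\CP\sharp\CPb$ have exotic smooth structures. We show that each has infinitely many.
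\end{abstract}

\maketitle

\section{Introduction}

How small can a closed simply connected $4$-manifold be if it carries more than one smooth structure? The rational surfaces have long been the test case. Exotic copies of $\CP\sharp k\CPb$, for which $c_1^2=9-k$, were found by S.~Donaldson for $k=9$ (\cite{d}), by D.~Kotschick for $k=8$ (\cite{k}) and by J.~Park for $k=7$ (\cite{p}). Park's use of rational blow-downs was extended to $k=6$ and $k=5$ in \cite{ss1} and \cite{pss}. Symplectic sums and torus surgeries then gave $k=3$ (\cite{ap1}, \cite{bk}, \cite{fps}), and A.~Akhmedov and B.~D.~Park reached $k=2$, that is, $c_1^2=7$ (\cite{ap2}).

The next value, $c_1^2=8$, belongs to $S^2\times S^2$ and $\CP\sharp\CPb$, and it has remained open. Candidates were proposed in \cite{fps} and \cite{ap3}, and another approach is studied in \cite{w}. R.~\.I.~Baykur recently proved that the candidates of \cite{fps} and \cite{ap3} are aspherical (\cite{b1}). The smallest simply connected exotic manifolds of signature zero known so far are his copies of $\sharp_3(S^2\times S^2)$ and $\sharp_3(\CP\sharp\CPb)$ (\cite{b2}). In Section 3 we prove the following.

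\begin{theorem}\label{main}
There are simply connected minimal symplectic $4$-manifolds $X_0$ and $X_1$ with $b_2^+=1$ and $c_1^2=8$ such that $X_0$ is homeomorphic but not diffeomorphic to $S^2\times S^2$, and $X_1$ is homeomorphic but not diffeomorphic to $\CP\sharp\CPb$.
\end{theorem}

In Section 4 we show that both homeomorphism types have infinitely many smooth structures. Hence so does every rational surface other than $\CP$. We do not settle the case of $\CP$. We also obtain an exotic orientable rational homology $4$-sphere with fundamental group $\Z_2$, and smooth structures on $\CP\sharp4\CPb$ which carry no Einstein metric.

Our manifolds are made from two copies of the complement of a nodal curve in a bielliptic surface. The gluing is a version, for immersed surfaces, of R.~Gompf's symplectic sum (\cite{g}). Near the nodes it is modelled on the $4$-fold sum of D.~McDuff and M.~Symington (\cite{ms}; see also \cite{sy} and the pinwheels of \cite{fs}), and we construct it directly. The curve comes from a translate of F.~Hirzebruch's configuration of four elliptic curves (\cite{h}). Related singular curves on bielliptic surfaces were used by L.~Di Cerbo and M.~Stover to build ball quotients (\cite{ds}). As in \cite{b2}, it is essential that the gluing hypersurfaces are not $\pi_1$-injective. The new point is a choice of gluing which forces the fundamental group to be solvable, so that it is trivial as soon as the first homology vanishes.

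\section{Preliminaries}

In this section we collect the results from Seiberg-Witten theory that we need, and one fact about fundamental groups. Paths are composed from left to right, and ${}^hg$ means $hgh^{-1}$.

\begin{theorem}[\cite{t1}, \cite{ll}; see \S2 and \S3 of \cite{p}]\label{sw1}
Let $X$ be a closed simply connected $4$-manifold with $b_2^+=1$ and $b_2^-\le9$. The small perturbation Seiberg-Witten invariant $SW_X^\circ$ is a diffeomorphism invariant with finite support. It differs from the invariant of either chamber by at most $1$, and it vanishes if $X$ has a metric of positive scalar curvature. If $\omega$ is a symplectic form on $X$ whose canonical class satisfies $K\cdot[\omega]>0$, then $SW^\circ_X(-K)=\pm1$.
\end{theorem}

\begin{theorem}[\cite{t1}, \cite{t2}]\label{sw2}
Let $(Z,\omega)$ be a closed symplectic $4$-manifold with $b_2^+>1$ and canonical class $K$. Then $SW_Z(K)=\pm1$, and $K$ is the only basic class $L$ with $L\cdot[\omega]=K\cdot[\omega]$.
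\end{theorem}

Next let $X$ be a closed simply connected $4$-manifold and $T\subset X$ a nullhomologous torus with meridian $\mu$. Let $\lambda$ be a push-off of an essential simple closed curve of $T$, and assume that $\lambda$ is nullhomologous in $X-T$. Remove a neighborhood of $T$ and glue in $T^2\times D^2$. We call the result $X(m)$ if the new meridian is $\mu+m\lambda$, and $Z$ if it is $\lambda$. Let $T_Z\subset Z$ be the core torus.

\begin{theorem}[\cite{mms}; see \S2 of \cite{fps}]\label{sw3}
Let $L$ be a characteristic class of $Z$ with $L\cdot T_Z=0$, and let $L_m$ be the characteristic class of $X(m)$ which agrees with $L$ on $X-T$. With suitable sign conventions, and in corresponding chambers if $b_2^+(X)=1$,
\[ SW_{X(m)}(L_m)=SW_X(L_0)+m\sum_{i\in\Z}SW_Z(L+2i[T_Z]). \]
\end{theorem}

The last fact is a special case of Lemma 1.5 in \cite{n}.

\begin{lemma}\label{nori}
Let $U\to B$ be a surjective algebraic submersion from a smooth complex surface to a smooth curve, with connected fibers. If $U_b$ is a general fiber, then $\pi_1(U_b)\to\pi_1(U)\to\pi_1(B)\to1$ is exact.
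\end{lemma}

\section{A Main Construction}

In this section we construct $X_0$ and $X_1$, compute their fundamental groups and prove Theorem~\ref{main}.

Put $\rho=e^{2\pi i/3}$ and $E=\C/\Z[\rho]$. Let $G$ be the group of affine maps of $\C^2$ generated by the translations in $\Z[\rho]^2$ and by
\[ x(z_1,z_2)=(\rho z_1,\ z_1+z_2+\tfrac13). \]
Let $e_1,e_2,f$ be the translations by $(1,0),(\rho,0),(0,\rho)$. Then $x^3$ is the translation by $(0,1)$, the elements $x^3$ and $f$ are central, and
\begin{equation}\label{G}
 xe_1x^{-1}=e_2x^3,\qquad xe_2x^{-1}=e_1^{-1}e_2^{-1}f .
\end{equation}
In particular $x,e_1,e_2$ generate $G$. On $E\times E$ the map $x$ has order $3$. A fixed point would have $z_1=-\frac13$ and $\rho z_1=z_1$ in $E$, which is impossible. So $Y=(E\times E)/\langle x\rangle$ is a smooth bielliptic surface, with $\pi_1(Y)=G$ and $e(Y)=0$. It is spin, because it has a spin cover of odd degree.

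Consider the elliptic curves $E_\infty=\{z_1=0\}$, $E_0=\{z_2=0\}$ and
\[ E_1=xE_0=\{z_2=\rho^2z_1+\tfrac13\},\qquad E_2=x^2E_0=\{z_2=-z_1+\tfrac23\}. \]
The differences of the slopes $0,\rho^2,-1$ are units, so any two of the four curves meet transversally in one point. The curve $E_0$ meets $E_\infty,E_2,E_1$ at the distinct points with first coordinates
\[ u=0,\qquad v=-\tfrac13,\qquad w=-\tfrac\rho3 , \]
respectively. By symmetry there are no triple points. Note that $x(v,0)=(w,0)$ in $\C^2$.

The image $C\subset Y$ of $E_0$ is therefore an immersed torus with one node $n$, which is the image of both $v$ and $w$. The image $A$ of $E_\infty$ is an embedded torus, and it meets $C$ only at the image $a$ of $u$. We identify $\pi_1(Y,a)$ with $G$ by lifting $a$ to the origin. Then
\[ \pi_1(E_0)=\langle e_1,e_2\rangle,\qquad \pi_1(A)=\langle x,f\rangle . \]
Put $D=C\cup A$, so that $e(Y-D)=2$. We also need the $x$-invariant curve $\{z_1=r\}$, where $r=(2+\rho)/3$. Its image $F\subset Y$ is an embedded torus which misses $A$ and meets $C$ once, at the image of $r\in E_0$. The normal bundles of $A$, of $F$ and of the immersion $E_0\to Y$ have degree zero.

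Choose a K\"ahler form $\omega$ on $Y$ such that each of the three double points of $D\cup F$ has a holomorphic chart in which $\omega$ is standard and the branches are the axes. To get one, take a local potential of any K\"ahler form with a nondegenerate minimum $0$ at the point. Replace it by its regularized maximum with $\kappa|z|^2+\kappa'$ for small $\kappa,\kappa'>0$, and rescale $z$. By the relative symplectic neighborhood theorem, the maps $E_0\to Y$ and $A\to Y$ extend to symplectic immersions of the products $E_0\times D^2$ and $A\times D^2$ with a small disk, which agree with these charts near the double points.

Write the normal coordinate as $\sqrt{2s}\,e^{i\theta}$ and allow $s=0$. This compactifies $Y-D$ to a symplectic manifold with corners $\Yh$. Its boundary consists of two {\em sides}, $\Sigma_C\times S^1$ and $\Sigma_A\times S^1$. Here $\Sigma_C$ is $E_0$ with $u,v,w$ replaced by boundary circles, and $\Sigma_A$ is $A$ with $a$ replaced by a boundary circle. Near a side we have $\omega=\omega_\Sigma+ds\wedge d\theta$. Near a boundary circle of $\Sigma_C$ or $\Sigma_A$ the chart gives coordinates $(t,\phi)$ with $\omega_\Sigma=dt\wedge d\phi$.

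There are two corner tori, over $a$ and over $n$. Near them we use the coordinates $(s_A,\theta_A;s_u,\theta_u)$ and $(s_v,\theta_v;s_w,\theta_w)$, where each pair is normal to the branch named in its index. On a given branch, $(s,\theta)$ is its own pair and $(t,\phi)$ is the other pair. The surface $\Sigma_A\times\{pt\}$ bounds a meridian of $C$. The surface $\Sigma_C\times\{pt\}$ bounds a meridian of $A$ and two meridians of $C$. Hence all meridians are nullhomologous in $\Yh$.

Call a pair of area-reversing diffeomorphisms $h_C$ of $E_0$ and $h_A$ of $A$ {\em admissible} if $h_C$ exchanges $u,w$ and fixes $v,r$, if $h_A$ fixes $a$, and if both are complex conjugation in the charts at these points. Let $\Yh^\pm$ be $\Yh$ with the form $\pm\omega$.

\begin{proposition}\label{glue}
An admissible pair and a number $\ep\in\{0,1\}$ determine a closed symplectic $4$-manifold $\Yh^+\cup\Yh^-$ with Euler characteristic $4$. The sides are glued by circle bundle maps covering $h_C$ and $h_A$, and all four corner tori are identified with a single torus $\Lambda$.
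\end{proposition}

\Pf Choose $\eta:\Sigma_C\to\R/2\pi\Z$ equal to $\phi$ near $u$, to $\pi-\phi$ near $w$, and to $0$ near $v$ and $r$. This is possible since the boundary degrees sum to zero. Extend the coordinates $s$ and $t$ to small negative values, and let $\psi$ be the flow of the vector field $V$ defined by $\iota_V\omega_\Sigma=-d\eta$. Near the two sides put
\begin{align*}
 \Psi_C(y,s,\theta)&=\bigl(h_C(\psi_{\ep s}(y)),\,-s,\ \theta+\ep\eta(y)+\pi\bigr),\\
 \Psi_A(y,s,\theta)&=\bigl(h_A(y),\,-s,\ \theta+\pi\bigr).
\end{align*}
Both maps pull $-\omega$ back to $\omega$. For $\Psi_C$, the flow contributes $-\ep\,ds\wedge d\eta$ and the rotation contributes $+\ep\,ds\wedge d\eta$. Glue the sides of $\Yh^+$ to those of $\Yh^-$ by the restrictions of these maps to $s=0$. Away from the corners the maps provide symplectic charts across the sides, in which $s>0$ belongs to $\Yh^+$ and $s<0$ to $\Yh^-$.

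Near the corners the maps send $(t,\phi;s,\theta)$ to
\[
\begin{array}{ll}
 (t-\ep s,\,-\phi;\,-s,\ \theta+\ep\phi+\pi)&\text{from $u$ to $w$},\\
 (t+\ep s,\,-\phi;\,-s,\ \theta+\ep\pi-\ep\phi+\pi)&\text{from $w$ to $u$},\\
 (t,\,-\phi;\,-s,\ \theta+\pi)&\text{at $v$, and on the side over $A$}.
\end{array}
\]
Give $\R^2\times T^2$ the form $d\xi_1\wedge d\alpha_1+d\xi_2\wedge d\alpha_2$. Embed neighborhoods of the four corners $a^\pm,n^\pm$ in it by setting their coordinates equal to
\begin{equation}\label{table}
\begin{array}{lll}
 a^+:&(\xi_1,\ \alpha_1;\ \xi_2,\ \alpha_2)&\text{on }\xi_1\ge0,\ \xi_2\ge0,\\
 n^-:&(\xi_1-\ep\xi_2,\ -\alpha_1;\ -\xi_2,\ \alpha_2+\ep\alpha_1+\pi)&\text{on }\xi_1\ge\ep\xi_2,\ \xi_2\le0,\\
 n^+:&(\ep\xi_2-\xi_1,\ \pi-\alpha_1;\ -\xi_2,\ \pi-\alpha_2-\ep\alpha_1)&\text{on }\xi_1\le\ep\xi_2,\ \xi_2\le0,\\
 a^-:&(-\xi_1,\ \alpha_1+\pi;\ \xi_2,\ -\alpha_2)&\text{on }\xi_1\le0,\ \xi_2\ge0.
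\end{array}
\end{equation}
These embeddings are symplectic and the four sectors tile the plane. Substitution shows that the gluing map at $u$ takes the row $a^+$ to the row $n^-$. Likewise the map at $v$ takes $n^+$ to $n^-$, the map at $w$ takes $n^+$ to $a^-$, and $\Psi_A$ takes $a^+$ to $a^-$. So (\ref{table}) is a symplectic chart around $\Lambda=\{\xi=0\}$ which is compatible with the charts across the sides. The sides and $\Lambda$ contribute nothing to the Euler characteristic, which is therefore $2e(Y-D)=4$. \EndPf

We now fix an admissible pair of involutions with the following properties.
\begin{itemize}
\item[(C)] $h_C$ acts on $\pi_1(E_0)$ by $e_1\mapsto e_1^{-1}e_2$, $e_2\mapsto e_2$. It has a lift to $\C$ which fixes $-\frac13$ and exchanges $0$ and $-\frac\rho3$.
\item[(A)] $h_A$ acts on $\pi_1(A)$ by $x\mapsto x$, $f\mapsto f^{-1}x^{-29}$.
\end{itemize}
Such a pair exists. The matrix in (C) defines a linear area-reversing involution $\ell$ of $\C$, and of the flat torus $E$ with the same area as $E_0$. Choose general points $v',r'$ on the fixed line of $\ell$ and a general pair $u',w'=\ell u'$, with Darboux charts in which $\ell$ is complex conjugation. By Moser's theorem and Hamiltonian isotopies, there is a symplectomorphism $E\to E_0$, homotopic to the identity, which carries the germs of these charts to the given ones. By moving the points along suitable paths we arrange that a lift takes $u',v',w'$ to $0,-\frac13,-\frac\rho3$. Conjugating $\ell$ by this map gives $h_C$. The construction of $h_A$ is the same, with a single point.

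\medskip
\noindent{\bf Definition} Let $X_\ep$ be the manifold given by Proposition~\ref{glue} for this pair. Let $\gamma\subset\operatorname{int}\Sigma_A$ be a simple closed curve in the class $x$, and let $T\subset X_\ep$ be the Lagrangian torus $\gamma\times S^1$ in the side $\Sigma_A\times S^1$.
\medskip

We shall prove that $\pi_1(X_\ep-T)$ is solvable. The first step concerns the group $\Delta=\pi_1(E\times E-\bigcup E_j)$, which is normal of index $3$ in $\pi_1(\Yh)$. For $j\in\{0,1,2,\infty\}$, let $R_j\subset\Delta$ be the normal closure of a meridian of $E_j$, and put $I_j=[\Delta,R_j]$. The kernel of $\pi_1(\Yh)\to G$ is $R_0R_1R_2R_\infty$. Conjugation by an element mapping to $x$ fixes $I_\infty$ and sends $I_0\to I_1\to I_2\to I_0$.

\begin{lemma}\label{comm}
$($i$)$ $R_j$ and $R_k$ commute for $j\ne k$.

$($ii$)$ Let $\Pi=\pi_1(\Sigma_C\times S^1)$, and map it to $\Delta$ by lifting this side to the side over $E_0$. Let $j\neq0$, and let $\Pi_j$ be the normal closure in $\Pi$ of the boundary torus over $E_0\cap E_j$. Then the image of $[\Pi,\Pi_j]$ is $I_j$.
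\end{lemma}

\Pf Projection along $E_j$ maps the complement of the four curves onto a once-punctured torus. Let $N_j$ be the kernel of the induced map on $\Delta$. By Lemma~\ref{nori}, $N_j$ is the image of the fundamental group of a general fiber. We may take this fiber to be a parallel copy of $E_j$ close to $E_j$, so a meridian of $E_j$ centralizes $N_j$. Since $N_j$ is normal, all of $R_j$ centralizes $N_j$. As $R_k\subset N_j$ for $k\ne j$, this proves (i).

The image of $\Pi$ is generated by $N_0$ and a meridian of $E_0$, and this meridian is central in it. Since $E_0\cdot E_j=1$, the group $N_0$ maps onto $\Delta/N_j$. Thus $\Delta=N_0N_j$, where $N_j$ centralizes $R_j$. It follows that $R_j$ is generated by the $N_0$-conjugates of one meridian of $E_j$, and that $[N_0,R_j]=[\Delta,R_j]$. This proves (ii). \EndPf

Fix a base point $*\in\Lambda$ and put $\Gamma=\pi_1(X_\ep-T,*)$. The point $*$ gives a base point on each corner torus of $\Yh^\pm$, and hence on each boundary torus of each side. For a corner $c\in\{a^\pm,n^\pm\}$ let $\Gamma_c\subset\Gamma$ be the image of $\pi_1(\Yh^\pm)$ based at $c$. Removing $T$ from the boundary of $\Yh^\pm$ does not change this fundamental group.

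In the side $\Sigma_C\times S^1$ of $\Yh^+$ choose a path $p$ from the base point at $u$ to the one at $v$, and a path $q$ from the base point at $v$ to the one at $w$. We choose them so that their projections to $E_0$ lift to paths from $0$ to $-\frac13$ and from $-\frac13$ to $-\frac\rho3$. Both are loops in $X_\ep-T$. By (C), in $\Yh^-$ the path $q^{-1}$ has the property that defines $p$, and $p^{-1}$ has the property that defines $q$. In particular $q\in\Gamma_{n^+}$ and $p\in\Gamma_{n^-}$, while $p$ joins the two corners of $\Yh^+$ and $q$ joins the two corners of $\Yh^-$.

The sides remain connected when $T$ is removed. So any loop in $X_\ep-T$ can be homotoped to cross them only at $*$, and is then a product of paths between base points in $\Yh^\pm$. We conclude that {\em the four groups $\Gamma_c$ generate $\Gamma$}.

\begin{lemma}\label{mer}
The normal closure $M\subset\Gamma$ of the meridians of $D$ in $\Yh^+$ and $\Yh^-$ is solvable.
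\end{lemma}

\Pf Let $b,b'$ be distinct points of $\{u,v,w\}$. Base $\Pi=\pi_1(\Sigma_C\times S^1)$ on the boundary torus at $b$, and take the commutator of $\Pi$ with the normal closure of the boundary torus at $b'$. Let $I^\pm(b,b')$ be the image of this subgroup in $\Gamma$, where the side is regarded as part of $\Yh^\pm$. The gluing gives
\[ I^+(b,b')=I^-(h_Cb,h_Cb'). \]

By Lemma~\ref{comm}, $I^\pm(u,w)$ and $I^\pm(u,v)$ are the images $I_1^\pm$ and $I_2^\pm$ of $I_1$ and $I_2$ at the corner $a^\pm$. At the corner $n^\pm$, both $I^\pm(v,u)$ and $I^\pm(w,u)$ are the image of $I_\infty$. Both $I^\pm(v,w)$ and $I^\pm(w,v)$ are the image of the group $I_j$ which belongs to the one curve among $E_0,E_1,E_2$ that does not pass through the lifted node. Therefore
\begin{equation}\label{chain}
\begin{split}
 I_2^+&=I^-(w,v)=I^-(v,w)=I^+(v,u)=I^+(w,u)=I_1^-,\\
 I_1^+&=I^-(w,u)=I^-(v,u)=I^+(v,w)=I^+(w,v)=I_2^-.
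\end{split}
\end{equation}

Let $g$ be a based loop in $(\Sigma_A-\gamma)\times S^1$ which represents $x\in\pi_1(A)$. By (A) it represents $x$ in both $\Yh^+$ and $\Yh^-$. So ${}^gI_j^\pm=I_{j+1}^\pm$ for $j\in\Z_3$, and
\[ I_0^-={}^gI_2^-={}^gI_1^+=I_2^+=I_1^- . \]
Conjugating by $g$ and using (\ref{chain}), we find that $I_0^\pm,I_1^\pm,I_2^\pm$ and all the groups in (\ref{chain}) are one group $I$. It is abelian, because $I_0$ and $I_1$ commute. At $a^\pm$ it is the image of the normal subgroup $I_0I_1I_2$, and at $n^\pm$ it is the image of the normal subgroup $I_\infty$. Thus every $\Gamma_c$ normalizes $I$, and $I$ is normal in $\Gamma$. Changing the corner in $\Yh^\pm$ conjugates the images of the $I_j$, so all four of them equal $I$ at every corner.

Now pass to $\Gamma/I$, and let $M_c$ be the image of $R_0R_1R_2R_\infty$ at the corner $c$. Meridians are now central in the image of $\Delta$. So $M_c$ is abelian, and it is generated by any four meridians, one for each $E_j$. Hence $M_c$ is also the image of the kernel of $\Pi\to\pi_1(E_0)$, where $\Pi$ is based on any boundary torus lying at $c$. The gluing preserves this kernel, so $M_{a^+}=M_{n^-}=M_{n^+}=M_{a^-}$. This group is normalized by every $\Gamma_c$, and so it equals $M/I$. Thus $I$ and $M/I$ are both abelian. \EndPf

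The quotient $\Gamma/M$ is handled by the following algebraic lemma.

\begin{lemma}\label{alg}
Let $Q$ be a group generated by two homomorphic images of $G$. Denote the images of $x,e_1,e_2,f$ by $x,e_1,e_2,f$ in the first and by $y,e_1',e_2',f'$ in the second. Suppose that
\begin{equation}\label{rel}
 e_2=e_2'=e_1e_1',\qquad y=(xy^{-1})\,x\,(xy^{-1})^{-1}.
\end{equation}
Then $Q$ is solvable. Its abelianization is generated by $x$, and there $y=x$ and $f=f'=-15x$.
\end{lemma}

\Pf Put $b=y^{-1}x$. The last relation says $yxy^{-1}=xy^{-1}x$, that is,
\[ xbx^{-1}=b^2 . \]
Let $H=\langle x,y\rangle=\langle x,b\rangle$ and $W=\langle x^3,y^3\rangle$. From $y^{-1}=bx^{-1}$ we get $x^3y^{-3}=b^8b^4b^2=b^{14}$. Since $b^7=x^{-3}b^{56}x^3$, it follows that $W=\langle x^3,b^7\rangle$. We have $xb^7x^{-1}=b^{14}$, $x^3\in W$ and $b^{\mp1}x^3b^{\pm1}=b^{\pm7}x^3$. So $W$ is normal in $H$, and $H/W$ is a quotient of the group
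\[ \Phi=\langle b,x\mid b^7=x^3=1,\ xbx^{-1}=b^2\rangle \]
of order $21$.

By (\ref{rel}), $\langle e_1,e_2\rangle=\langle e_1',e_2'\rangle$. Call this group $L$, and let $P$ be the group generated by its $H$-conjugates. Then $P$ is normal and $Q=HP$. Both $x^3$ and $y^3$ centralize $L$. As $W$ is normal in $H$, it centralizes $P$. By (\ref{G}), $x^3$ and $y^3$ lie in $P$. Hence $W$ is a central subgroup of $P$, it is normal in $Q$, and $Q/P$ is a quotient of $\Phi$. It remains to prove that $P/W$ is abelian.

Work modulo $W$ and put $e=e_2=e_2'$. By (\ref{G}), $e_1={}^{x^{-1}}e$ and $e_1'={}^{y^{-1}}e$. So $P/W$ is generated by the elements ${}^he$ with $h\in\Phi$, and (\ref{rel}) gives
\[ {}^he={}^{hx^{-1}}e\cdot{}^{hy^{-1}}e . \]
Let $B$ be the set of $h\in\Phi$ such that ${}^he$ commutes with $e$. We must show that $B=\Phi$. The set $B$ is closed under inversion. It contains the powers of $x$ and of $y$, because the translations form an abelian normal subgroup of $G$. If it contains two of $h,hx^{-1},hy^{-1}$, then it contains the third. Writing $i_k$ for $b^ix^k$, with $i\in\Z_7$, these triples are
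\[ \{i_0,\,i_2,\,(i+1)_2\},\qquad \{i_1,\,i_0,\,(i+2)_0\},\qquad \{i_2,\,i_1,\,(i+4)_1\}. \]
We start from $0_0,\,0_1,\,0_2,\,y=5_1$ and $y^{-1}=1_2$, and obtain in turn
\[
\begin{array}{lll}
 2_0\text{ from }\{0_1,0_0,2_0\},&\quad 1_1\text{ from }\{1_2,1_1,5_1\},&\quad 4_1\text{ from }\{0_2,0_1,4_1\},\\
 4_2\text{ from }\{4_2,4_1,1_1\},&\quad 3_2=(1_1)^{-1},&\quad 3_0\text{ from }\{3_0,3_2,4_2\},\\
 1_0\text{ from }\{1_1,1_0,3_0\}.
\end{array}
\]
So $B$ contains $b,b^2,b^3$ and their inverses, that is, every $i_0$. The second family of triples then gives every $i_1$, and inversion gives every $i_2$. Hence $Q$ is solvable.

In the abelianization, (\ref{rel}) gives $y=x$, and (\ref{G}) gives $e_1=e_1'=e+3x$ and $f=f'=3e+3x$. Then $e=e_1+e_1'$ gives $e=-6x$, and so $f=f'=-15x$. \EndPf

\begin{proposition}\label{solv}
The group $\Gamma=\pi_1(X_\ep-T)$ is solvable. Its abelianization is generated by the class $x$ of $\gamma$, and the class $f$ from either half equals $-15x$.
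\end{proposition}

\Pf Put $Q=\Gamma/M$. The corners $a^\pm$ give homomorphisms $G\to Q$, which we write as $k\mapsto k^\pm$. We apply Lemma~\ref{alg} to the two homomorphisms
\[ k\mapsto k^+\qquad\text{and}\qquad k\mapsto k'=(pq)\,k^-(pq)^{-1}. \]
Write $x=x^+$ and $y=x'$.

Since $x(v,0)=(w,0)$, the loop $pqp^{-1}$ in $\Yh^+$ lifts to a path from the origin to its image under $x$. So $x=pqp^{-1}$. In $\Yh^-$ the roles of $p,q$ are played by $q^{-1},p^{-1}$, so $x^-=q^{-1}p^{-1}q$. Therefore
\[ y=p^{-1},\qquad pq=xy^{-1}. \]
In particular $p$ and $q$ lie in $\langle x,y\rangle$. The groups $\Gamma_{n^\pm}$ are conjugate to $\Gamma_{a^\pm}$ by $p$ and $q$, so our two images of $G$ generate $Q$.

The loop $g$ in the proof of Lemma~\ref{mer} shows that $x^-=x^+$. This is the last relation in (\ref{rel}). Finally let $k\in\pi_1(E_0)$. Modulo $M$, a loop of class $k$ based at $u$ is the conjugate by $pq$ of a loop of class $k$ based at $w$. In $\Yh^-$ the latter is a loop of class $h_{C*}k$ based at $u$. Thus $k^+=(h_{C*}k)'$, and (C) gives the other relations in (\ref{rel}).

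By Lemmas~\ref{mer} and~\ref{alg}, $\Gamma$ is solvable. The meridians are nullhomologous in $\Yh^\pm$, so $\Gamma$ and $Q$ have the same abelianization. \EndPf

\noindent{\em Proof of Theorem~\ref{main}} : {\em Simple connectivity} -- The group $\pi_1(X_\ep)$ is a quotient of $\Gamma$, so it is solvable. In $X_\ep$ the whole side over $A$ is glued, and (A) gives the further relation $f=-f'-29x$ in homology. By Proposition~\ref{solv} this reads $-30x=-29x$. So $H_1(X_\ep;\Z)=0$, and a perfect solvable group is trivial.

Since $e(X_\ep)=4$, we have $b_2=2$. A simply connected symplectic $4$-manifold has odd $b_2^+$. Hence $b_2^+=b_2^-=1$ and $c_1^2=2e+3\sigma=8$.

{\em The smooth structure} -- Near $r$, the torus $F$ is a normal disk of $C$. Since $h_C(r)=r$ and $\eta=0$ near $r$, the two punctured copies of $F$ join to form an embedded symplectic surface $S\subset X_\ep$ of genus $2$. Push-offs of $F$ through a nearby fixed point of $h_C$ join in the same way, so $S^2=0$. The adjunction formula gives $K\cdot S=2$.

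The nonzero class $[S]$ has square zero and positive area, so it lies in the closure of the component of the positive cone that contains $[\omega]$. Since $K^2=8$ and $K\cdot S>0$, the class $K$ lies in the same component. Hence $K\cdot[\omega]>0$. By Theorem~\ref{sw1}, $X_\ep$ has no metric of positive scalar curvature. So it is diffeomorphic to neither $S^2\times S^2$ nor $\CP\sharp\CPb$.

{\em $X_0$ is even} -- In the sides of $\Yh^+$ take the sections $\Sigma_C\times\{\pi/2\}$ and $\Sigma_A\times\{\pi/2\}$. By (\ref{table}) with $\ep=0$, their union $S'$ is given near $\Lambda$ by
\[ \{\xi_2=0,\ \alpha_2=\pi/2\}\cup\{\xi_1=0,\ \alpha_1=\pi/2\}. \]
So $S'$ is a closed immersed symplectic surface with one positive double point. The directions $\pm\partial_\theta$ define a line field in its normal bundle, which therefore has Euler number zero. Thus $S'^2=2$. The surface $S$ crosses the sides in the circle $\{r\}\times S^1$, so $S\cdot S'=1$. Hence $S$ and $S'$ span $H_2(X_0;\Z)$, and the intersection form is even.

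{\em $X_1$ is odd} -- Suppose that $X_1$ has a spin structure. Restriction $H^1(Y;\Z_2)\to H^1(Y-D;\Z_2)$ is bijective because the meridians are nullhomologous. As $Y$ is spin, the induced spin structure on the interior of $\Yh^+$ extends over $Y$.

The tori $\{\xi\}\times T^2$ near $\Lambda$, framed by $\partial_{\xi_1}$ and $\partial_{\xi_2}$, inherit a spin structure which does not depend on $\xi$. It defines a function $\chi:H_1(T^2;\Z_2)\to\Z_2$ with $\chi(\beta+\beta')=\chi(\beta)+\chi(\beta')+\beta\cdot\beta'$, which vanishes on the circles that inherit the bounding spin structure. For $\xi$ inside the sector $a^+$ or $n^+$, the torus is a product of two circles in a chart of $Y$, so $\chi$ vanishes on both factors. By (\ref{table}) with $\ep=1$, these factors are $(1,0),(0,1)$ at $a^+$ and $(1,1),(0,1)$ at $n^+$. This contradicts the formula for $\chi$. So $X_1$ is not spin.

Freedman's theorem (\cite{f}) now identifies the homeomorphism types of $X_0$ and $X_1$.

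{\em Minimality} -- The manifold $X_0$ is minimal because it is even. Suppose that $X_1$ contains a symplectic $(-1)$-sphere, of class $\mathcal E$. Let $\mathcal H$ be the generator of $\mathcal E^\perp$ with positive area. Then $K=3\mathcal H+\mathcal E$, and $[S]$ is a positive multiple of $\mathcal H\pm\mathcal E$. From $K\cdot S=2$ we get $[S]=\mathcal H+\mathcal E$, so $S\cdot\mathcal E=-1$. Choose a tame almost complex structure for which $S$ is holomorphic. The class $\mathcal E$ is represented by a union of holomorphic spheres (\cite{mc}), and none of them has image $S$. Positivity of intersections gives $S\cdot\mathcal E\ge0$, a contradiction. \EndPf

{\em Remark 1.} The obstruction in \cite{b1} applies to aspherical pieces glued along $\pi_1$-injective faces. Our sides are not $\pi_1$-injective. For instance, Lemma~\ref{comm} shows that the loops around two different boundary circles of $\Sigma_C$ commute in $\Yh$.

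\medskip
{\em Remark 2.} Freedman's theorem leaves only one larger value for a simply connected $4$-manifold with $b_2^+=1$, namely $c_1^2=9$ for a copy of $\CP$. Our construction has signature zero and does not reach it. We also do not know whether $X_0$ or $X_1$ has a complex structure.

\section{Further Exotic Smooth Structures}

In this section we first apply the reverse engineering method of R.~Fintushel, B.~D.~Park and R.~Stern (\cite{fps}) to the torus $T$. We then give two further applications.

\begin{theorem}\label{inf}
Each of $S^2\times S^2$ and $\CP\sharp\CPb$ has infinitely many pairwise non-diffeomorphic smooth structures.
\end{theorem}

\Pf Write $X=X_\ep$. The torus $T$ has square zero and area zero, and $[\omega]^\perp$ is negative definite. So $T$ is nullhomologous, and $H_1(X-T;\Z)$ is infinite cyclic, generated by the meridian $\mu$.

Compose $h_A$ with an area-preserving Dehn twist supported near $\gamma$, with the sign chosen so that the composite sends $f$ to $f^{-1}x^{-30}$. The pair is still admissible, so Proposition~\ref{glue} gives a symplectic manifold $Z$, which contains the Lagrangian torus $T_Z=\gamma\times S^1$. The exteriors of $T\subset X$ and $T_Z\subset Z$ are the same. The meridian $\lambda$ of $T_Z$ differs from $\mu$ by a parallel copy of $\gamma$, so it is a push-off of $\gamma\subset T$. Push a loop of class $f$ that meets $\gamma$ once across the side of $Z$. This sweeps out an annulus which meets $T_Z$ once. By Proposition~\ref{solv},
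\[ \pm[\lambda]=f+f'+30x=0\quad\text{in }H_1(X-T;\Z). \]
We are therefore in the situation of Theorem~\ref{sw3}.

Each $X(m)$ has trivial first homology. Its fundamental group is a quotient of the solvable group $\Gamma$, so it is simply connected. Also $b_2(X(m))=2$. Every class in $H_2(X;\Z)$ is represented in $X-T$, so $X(m)$ has the same intersection form as $X$. Hence $X(m)$ is homeomorphic to $X$.

The manifold $Z$ has $H_1=\Z$, $e=4$ and $\sigma=0$, so $b_2^+(Z)=2$. The class $[T_Z]$ has infinite order, since its meridian is nullhomologous in the exterior. As $T_Z$ is Lagrangian, this class is orthogonal to the symplectic class and to $K_Z$. Theorem~\ref{sw2} gives $\sum_iSW_Z(K_Z+2i[T_Z])=\pm1$. By Theorems~\ref{sw3} and~\ref{sw1}, the largest value of $|SW^\circ_{X(m)}|$ tends to infinity with $m$. This number is a diffeomorphism invariant, and the theorem follows. \EndPf

Together with the results of \cite{ap2} for $\CP\sharp k\CPb$, $k\ge2$, this shows that every rational surface other than $\CP$ has infinitely many smooth structures.

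Free involutions on exotic rational surfaces have been used to produce small exotic manifolds with fundamental group $\Z_2$ (\cite{ss2}, \cite{bss}; see also \cite{b2}). The manifold $X_0$ gives an example with $b_2=0$.

\begin{theorem}
The manifold $X_0$ has a free anti-symplectic involution. The quotient is homeomorphic, but not diffeomorphic, to one of the two $S^2$-bundles over ${\mathbf{RP}}^2$ with orientable total space.
\end{theorem}

\Pf For $\ep=0$ the maps $\Psi_C$ and $\Psi_A$ are involutions. So the exchange of $\Yh^+$ and $\Yh^-$ defines an involution $\tau$ of $X_0$. In the charts across the sides it is given by $\Psi_C$ and $\Psi_A$. In the chart (\ref{table}) it is
\[ (\xi_1,\alpha_1;\xi_2,\alpha_2)\mapsto(-\xi_1,\alpha_1+\pi;\xi_2,-\alpha_2). \]
Thus $\tau$ is smooth, free and anti-symplectic, and it preserves the orientation. The quotient has $\pi_1=\Z_2$, $e=2$ and $b_2=0$, and its universal cover is spin.

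By Theorem C of \cite{hk}, a closed oriented topological $4$-manifold with finite cyclic fundamental group is determined by this group, its intersection form, its $w_2$-type and its Kirby-Siebenmann invariant. The two bundles have $\pi_1=\Z_2$ and $b_2=0$. One is spin and the other is not, and both are covered by $S^2\times S^2$. So $X_0/\tau$ is homeomorphic to one of them. A diffeomorphism would lift to the universal covers, contrary to Theorem~\ref{main}. \EndPf

Finally we turn to Einstein metrics. Park's paper \cite{p} gave a smooth structure on $\CP\sharp8\CPb$ with no Einstein metric. R.~R\u{a}sdeaconu and I.~\c{S}uvaina found infinitely many such structures on $\CP\sharp k\CPb$ for $5\le k\le8$ (\cite{rs}). Like them, we use the following result of C.~LeBrun.

\begin{theorem}[\cite{l}]\label{leb}
Let $X$ be a closed oriented $4$-manifold with a nontrivial Seiberg-Witten invariant and with $2e+3\sigma>0$. If $k\ge\frac13(2e+3\sigma)(X)$, then $X\sharp k\CPb$ has no Einstein metric.
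\end{theorem}

\begin{theorem}
The manifold $\CP\sharp4\CPb$ has infinitely many smooth structures which carry no Einstein metric.
\end{theorem}

\Pf Take the manifolds $X_1(m)$ from the proof of Theorem~\ref{inf}, with $m$ large. They have $SW^\circ\ne0$ and $2e+3\sigma=8$. By Theorem~\ref{leb}, $X_1(m)\sharp3\CPb$ has no Einstein metric. These blow-ups are all homeomorphic to $\CP\sharp4\CPb$. By the blow-up formula their Seiberg-Witten invariants take unbounded values, so infinitely many of them are distinct. \EndPf

\end{document}
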